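\documentclass[11pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[top=2cm, bottom=2.8cm, left=3cm, right=3cm]{geometry}

\newtheorem{thm}{Theorem}[section]
\newtheorem{corollary}[thm]{Corollary}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{proposition}[thm]{Proposition}
\theoremstyle{remark}
\newtheorem{question}[thm]{Question}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\K}{\mathcal{K}}
\newcommand{\En}{\mathcal{E}}
\newcommand{\Ly}{\mathsf{L}}
\newcommand{\one}{\mathbf{1}}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\Per}{Per}
\DeclareMathOperator{\Cp}{Cap}
\DeclareMathOperator{\Div}{div}
\DeclareMathOperator{\tr}{tr}

\title{Min-Max Widths with an $L^1$ Bound on Negative Ricci Curvature}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
For a closed Riemannian $n$-manifold of volume $V$, we show that the $k$-th min-max width is at most $C_n\big(V^{\frac{n-1}{n}}k^{\frac1n}+V^{\frac12}\|\Ric_-\|_{L^1}^{1/2}\big)$. In particular, the volume and the integral of the negative part of the Ricci curvature bound the area of the smallest closed minimal hypersurface. The integrability exponent $1$ is optimal in every dimension.
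\end{abstract}
\maketitle

\section*{Introduction}

The Width-Volume Inequality says that a bounded open subset of $\R^n$ of volume $V$ can be swept out by hypersurfaces of area at most $C_nV^{(n-1)/n}$ \cite{Gu1}. On a closed manifold $M$, the best possible area bound for a sweepout is the width $\omega_1(M)$. By the work of Almgren, Pitts and Schoen--Simon \cite{Al,Pi,SS}, an upper bound for the width produces a closed minimal hypersurface of controlled area. The width is the first term of Gromov's volume spectrum $\omega_1(M)\le\omega_2(M)\le\cdots$ \cite{Gr,Gu2}, which obeys the Weyl law $\omega_k(M)\sim a_nV^{(n-1)/n}k^{1/n}$ of Liokumovich, Marques and Neves \cite{LMN}.

The volume of a closed manifold does not bound its width, even for metrics on the $3$-sphere \cite{PS}. On surfaces it is enough to know the genus as well, by theorems of Balacheff--Sabourau \cite{BS} and Liokumovich \cite{Li}. In higher dimensions, Glynn-Adey--Liokumovich \cite{GL} and Sabourau \cite{Sa} obtained bounds from a pointwise lower bound on the Ricci curvature. The strongest result of this kind is due to Wang \cite{Wa}, and implies that
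\begin{equation}\label{known}
\omega_k(M)\le C_n\left(V^{\frac{n-1}{n}}k^{\frac1n}+V\,\|\Ric_-\|_{L^\infty}^{1/2}\right).
\end{equation}
Here $\Ric_-$ is the smallest nonnegative function with $\Ric\ge-\Ric_-\,g$. Since a bound by the genus is a bound by an integral of curvature, one is led to the following question.

\begin{question}\label{Question}
For which $p$ does \eqref{known} hold with $\|\Ric_-\|_{L^\infty}$ replaced by $\big(\frac1V\int_M\Ric_-^p\big)^{1/p}$?
\end{question}

The proofs in \cite{GL,Sa,Wa} rest on volume comparison for metric balls. This tool extends to $p>n/2$ by the work of Gallot \cite{Ga} and Petersen--Wei \cite{PW}, and examples show that the comparison theory breaks down for $p\le n/2$ \cite{Ga,Au}. For $p=1$ and $n\ge3$ the reason is easy to see. A neck of radius $\varrho$ joining two distant points adds only $O(\varrho^{n-2})$ to $\int\Ric_-$. By adding many necks one can make the diameter as small as one likes while hardly changing the volume or $\int\Ric_-$. As far as we know, Question \ref{Question} has been open for all $1\le p\le n/2$ in every dimension $n\ge3$.

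We show that the answer is $p\ge1$, independently of the dimension.

\begin{thm}\label{MainThm}
Let $(M,g)$ be a closed connected Riemannian manifold of dimension $n\ge2$ and volume $V$. Then, for every $k\ge1$,
\begin{equation}\label{main}
\omega_k(M)\le C_n\left(V^{\frac{n-1}{n}}k^{\frac1n}+V^{\frac12}\Big(\int_M\Ric_-\Big)^{\frac12}\right).
\end{equation}
\end{thm}

\begin{corollary}\label{MinCor}
If $n\ge3$, then $M$ contains a closed embedded minimal hypersurface, smooth outside a closed set of Hausdorff dimension at most $n-8$, of area at most $C_n\big(V^{(n-1)/n}+(V\int_M\Ric_-)^{1/2}\big)$.
\end{corollary}

By H\"older's inequality, Theorem \ref{MainThm} gives a positive answer to Question \ref{Question} for all $p\ge1$. At the critical exponent it gives
\[
\omega_k(M)\le C_nV^{\frac{n-1}{n}}\Big(k+\int_M\Ric_-^{n/2}\Big)^{\frac1n}.
\]
In Subsection \ref{sec:examples} we show that the answer is negative for $p<1$, and that Ricci curvature cannot be replaced by scalar curvature when $n\ge4$. For $n=2$ the theorem follows from \cite{Li}. The results of \cite{GL,Wa} apply to a whole conformal class, and we do not claim an extension of that aspect of them.

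To prove Theorem \ref{MainThm} we cut $M$ repeatedly at decreasing scales, as in \cite{BS,Li,GL,Wa}. What is needed is a substitute for covering by metric balls. We measure sets by the capacity
\[
\Cp_t(E)=\inf\{\En_t(\phi):\phi\in W^{1,2}(M),\ \phi\ge1\text{ a.e. on }E\},\qquad \En_t(\phi)=\int_M\big(\phi^2+t|\nabla\phi|^2\big).
\]
A Euclidean ball of radius $\sqrt t$ has capacity comparable to $t^{n/2}$, and sets of at most this capacity take over the role of balls.

\begin{thm}\label{CoverThm}
There is an absolute constant $C_0$, and for each $\theta\in(0,1)$ a constant $C_\theta=C(n,\theta)$, with the following property. Let $\K>0$ satisfy $\K\ge\int_M\Ric_-$ and let $t>0$. Then there is a set $J\subset M$ with $\Cp_t(J)\le C_\theta t\K$ such that every Borel set $E\subset M$ is covered, up to a null set, by $J$ and finitely many sets $E_0,\dots,E_N$ satisfying
\begin{equation}\label{cover}
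\Cp_t(E_0)\le C_0\theta\Cp_{t/\theta}(E),\qquad \max_{i\ge1}\Cp_t(E_i)\le C_\theta t^{n/2},\qquad \sum_{i\ge1}\Cp_t(E_i)\le C_\theta\Cp_{t/\theta}(E).
\end{equation}
\end{thm}

The sets $E_i$ are superlevel sets of modified heat kernels. When $\Ric\ge0$, the Li--Yau inequality \cite{LY} bounds the Fisher information of the heat kernel by $n/2t$. Versions of the Li--Yau inequality are known for $p>n/2$ \cite{ZZ} and under Kato conditions \cite{Ca}. In Proposition \ref{Fisher} we show that for $p=1$ the Fisher information bound survives on average, with its sharp constant, after a small amount of heat is discarded. The key step, Lemma \ref{Bochner}, integrates the Bochner formula for an essentially bounded vector field that approximates the logarithmic gradient of a solution. This field comes from one implicit step of a flux-limited diffusion \cite{Bre}, an equation close to the regularized inverse mean curvature flow of \cite{HI}. Related computations for the $p$-Laplacian appear in \cite{KN,CM}. The sharp constant allows us to sum over all small scales, in the spirit of Nash's entropy method \cite{Na}. The outcome is Theorem \ref{HeatThm}, an averaged form of the Cheeger--Yau lower bound \cite{CY}, from which Theorem \ref{CoverThm} follows by a random covering.

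The paper is organized as follows. Section \ref{sec:background} fixes notation and collects standard facts. Section \ref{sec:Fisher} contains the Fisher information estimate and Section \ref{sec:lower} the heat kernel lower bound. In Section \ref{sec:sweep} we prove Theorems \ref{CoverThm} and \ref{MainThm} and give the examples.

\section{Background}\label{sec:background}

Throughout, $M$ is closed and connected, and $\K>0$ is a number with $\K\ge\int_M\Ric_-$. The letter $C$ denotes constants depending only on $n$. Sets are Borel and are considered up to null sets, $|E|$ is the volume of $E$, and families of functions are jointly measurable.

We use the definition of the widths in \cite{MN,LMN}. The space of mod $2$ boundaries of sets of finite perimeter, with the flat topology, has a nonzero class $\bar\lambda\in H^1(\,\cdot\,;\mathbb Z_2)$. It detects the loops along which a set is exchanged with its complement. A continuous map from a finite complex to this space is a $k$-sweepout if the pullback of $\bar\lambda^k$ is nonzero. It has no concentration of mass if the mass of its cycles in balls of radius $\varrho$ tends to zero uniformly as $\varrho\to0$. Then $\omega_k(M)$ is the infimum, over $k$-sweepouts with no concentration of mass, of the supremum of the mass. For $n\ge3$, every such $1$-sweepout gives a minimal hypersurface, with the regularity stated in Corollary \ref{MinCor}, whose area is at most the supremum of the mass \cite{Pi,SS,MN}. So the corollary follows from Theorem \ref{MainThm}.

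If $A$ is in the Boolean algebra generated by sets of finite perimeter $E_1,\dots,E_N$, then its essential boundary lies in the union of theirs. Hence, for every open set $U$,
\begin{equation}\label{Boolean}
\Per(A;U)\le\sum_i\Per(E_i;U).
\end{equation}
The capacity $\Cp_t$ is monotone and finitely subadditive, with $\Cp_t(E)\ge|E|$ and $\Cp_t(M)=V$. In its definition one may assume $0\le\phi\le1$.

Let $P_t=e^{t\Delta}$ and let $p_t(x,y)$ be its kernel. The spectral theorem gives
\begin{equation}\label{spectral}
\|f-P_tf\|_2^2\le t\|\nabla f\|_2^2,\qquad t\|\nabla P_tf\|_2^2\le\|f\|_2^2,\qquad\|P_{t+r}f-P_tf\|_2\le\tfrac rt\|f\|_2.
\end{equation}
By Jensen's inequality, applying an average of the operators $P_t$ to $f$ does not increase $\int G(f)$ for convex $G$, and does not decrease it for concave $G$. On a fixed closed manifold, the short time asymptotics of the heat kernel give (see \cite{Ni})
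\begin{equation}\label{short}
\sup p_t=O(t^{-n/2}),\qquad\int p_t(x,y)\log p_t(x,y)\,dy=-\frac n2\log(4\pi et)+o(1)
\end{equation}
as $t\to0$, uniformly in $x$. We will not use any rate in \eqref{short}.

The Fisher information of $w\ge0$ is
\[
I(w)=\int_{\{w>0\}}\frac{|\nabla w|^2}{w}=4\int|\nabla\sqrt w|^2 .
\]
It is convex and homogeneous of degree one. Since $\iint p_s(y,y')(f(y)-f(y'))^2\le2s\|\nabla f\|_2^2$, the Cauchy--Schwarz inequality with $f=\sqrt w$ gives
\begin{equation}\label{Hellinger}
\|P_sw-w\|_1\le\iint p_s(y,y')|w(y)-w(y')|\,dy\,dy'\le\Big(2sI(w)\int w\Big)^{1/2}.
\end{equation}
We decompose $w$ into the layers $\Ly_\zeta w=(1-\frac{\zeta}{2w})_+$, $\zeta>0$, which take values in $[0,1]$. Pointwise,
\begin{equation}\label{layers}
\int_0^\infty\Ly_\zeta w\,d\zeta=w,\qquad\int_0^\infty\one_{\{\Ly_\zeta w>0\}}\,d\zeta=2w,\qquad\int_0^\infty|\nabla\Ly_\zeta w|^2\,d\zeta=\frac23\frac{|\nabla w|^2}{w}.
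\end{equation}

A \emph{subsolution} on a time interval is a nonnegative Lipschitz function $w_s(y)$ with $\partial_sw\le\Delta w$ weakly. Its mass $\int w_s$ is nonincreasing. Averages of subsolutions are subsolutions, and so are their compositions with nonnegative, nondecreasing convex functions.

Finally, let $\{\xi_i\}$ be a Poisson process whose intensity is a finite measure $\mu$. We use the formulas \cite{LP}
\begin{equation}\label{Poisson}
\EE\prod_i(1-f(\xi_i))=e^{-\int f\,d\mu},\qquad
\EE\sum_{i_1,\dots,i_l}\prod_{a=1}^lh(\xi_{i_a})\prod_{j\ne i_1,\dots,i_l}(1-f(\xi_j))=\Big(\int h\,d\mu\Big)^le^{-\int f\,d\mu},
\end{equation}
where $0\le f\le1$, $h\ge0$, and the sum is over distinct indices.

\section{Fisher Information of the Heat Kernel}\label{sec:Fisher}

The goal of this section is Proposition \ref{Fisher}. We first treat bounded solutions of the heat equation at times of order one, and then pass to the heat kernel.

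\subsection{An Integrated Bochner Inequality}

Let $0\le\gamma\le\frac1{8n}$, $q=1-\gamma$ and $0<\beta\le\frac12$. For smooth $u\ge\beta$ put
\begin{gather*}
N_\gamma(u)=\int(u^q-\beta^q),\qquad I_\gamma(u)=\int u^{q-2}|\nabla u|^2,\\
D_\gamma(u)=\int\Big(2u^{q-2}(\Delta u)^2-(1+\gamma)u^{q-3}\Delta u\,|\nabla u|^2\Big).
\end{gather*}
Along the heat flow, integration by parts gives
\begin{equation}\label{flow}
\frac{d}{dt}N_\gamma=\gamma qI_\gamma,\qquad\frac d{dt}I_\gamma=-D_\gamma.
\end{equation}
Define $n_\gamma$ by $1/n_\gamma=q^2(\frac1n-2\gamma)$, so that $n_0=n$ and $n_\gamma\le2n$. The next lemma is the only place where curvature enters.

\begin{lemma}\label{Bochner}
There is $\Lambda=\Lambda(n)\ge1$ such that the following holds. Suppose that $\K\le\beta^\Lambda m$, and that $u$ is smooth with
\[
\beta\le u\le2,\qquad|\Delta u|\le\beta^{-1},\qquad\max\big\{\|u-\beta\|_2^2,\ \|\nabla u\|_2^2,\ \|\Delta u\|_2^2\big\}\le\beta^{-2}m .
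\]
Then for $0\le b\le n\beta^{-3}$,
\begin{equation}\label{static}
D_\gamma(u)\ge\frac2{n_\gamma}\big(2bI_\gamma(u)-b^2N_\gamma(u)\big)-\beta m.
\end{equation}
\end{lemma}

\begin{proof}
Write $a\lesssim a'$ for $a\le\beta^{-C}a'$, where $C$ depends on $n$ but not on $\Lambda$. Put $\epsilon=\beta^\Lambda$, $L=\epsilon^{-1/4}$ and $\tau=\beta^2/2$. Fix $\iota\in(0,1)$ with $\iota\max\Ric_-\le\epsilon$, and define on tangent vectors
\[
\Psi(\xi)=(1-\iota)L^2\big(\sqrt{1+|\xi|^2/L^2}-1\big)+\tfrac\iota2|\xi|^2 .
\]

\emph{Step 1: an auxiliary function.} The function $f=u-\tau\Delta u$ takes values in $[\beta/2,3]$. Let $\rho=\exp h$ solve
\begin{equation}\label{resolvent}
\rho-\tau\Div(\rho X)=f,\qquad X=\Psi'(\nabla h).
\end{equation}
In terms of $h$ the equation reads $\Div X+\langle X,\nabla h\rangle=(1-f\exp(-h))/\tau$. It is uniformly elliptic, has quadratic growth in $\nabla h$, and has invertible linearization. The maximum principle gives $\min f\le\rho\le\max f$. So a smooth solution exists by the continuity method, starting from $f=1$, and the estimates of \cite[Chapter 4]{LU}. We make no further use of these estimates.

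Put
\[
e=\langle X,\nabla h\rangle,\qquad H=\Div X,\qquad A=H+e=\frac{\rho-f}{\tau\rho},\qquad v=\rho-u,
\]
and abbreviate $\Psi(\nabla h)$ to $\Psi$. Then $|A|\lesssim1$ and $\rho A=\Delta u+v/\tau$. We have $X=\varsigma\nabla h$, where $\varsigma$ is a decreasing function of $|\nabla h|$ with $(1+|\nabla h|^2/L^2)^{-1/2}\le\varsigma\le1$. In particular $1-\varsigma\le\varsigma^2|\nabla h|^2/L^2$. Together with the convexity of $\Psi$ this gives
\begin{equation}\label{elementary}
|X|^2\le e,\qquad\Psi\le e\le2\Psi\le|\nabla h|^2,\qquad|X-\nabla h|^2\le|\nabla h|^2-e\le\frac{e^2}{L^2}.
\end{equation}
Multiply $v-\tau\Div(\rho X)=-\tau\Delta u$ by $v$ and integrate. Using $|X|^2\le e$ we get
\[
\|v\|_2^2+\tau\int\rho^2e\le\tau\|\nabla u\|_2^2+\tau^2\|\Delta u\|_2^2 .
\]
Hence $\int A^2+\int e\lesssim m$. Since $|X|\le L+\iota|\nabla h|$ and $\iota|\nabla h|^2\le e$, it follows that
\begin{equation}\label{ricerror}
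\int\rho^q\Ric_-|X|^2\lesssim L^2\K+\epsilon\int e\lesssim\epsilon^{1/2}m.
\end{equation}

\emph{Step 2: the Bochner formula.} Every vector field satisfies
\[
\Div(\nabla_XX)=X(\Div X)+\tr(\nabla X\circ\nabla X)+\Ric(X,X).
\]
For our field, $\langle\nabla h,\nabla_XX\rangle=X(e-\Psi)$ and $\Div(\rho^qX)=\rho^q(A-\gamma e)$. Integrating against $\rho^q$ therefore gives
\begin{equation}\label{Reilly}
\int\rho^q\big(\tr(\nabla X\circ\nabla X)+\Ric(X,X)\big)=\int\rho^q(A-\gamma e)(A-\gamma e-q\Psi).
\end{equation}
The endomorphism $\nabla X=\Psi''(\nabla h)\nabla^2h$ is the product of a positive definite and a symmetric one. So it has real eigenvalues, and $\tr(\nabla X\circ\nabla X)\ge H^2/n$. On the right of \eqref{Reilly},
\[
(A-\gamma e)(A-\gamma e-q\Psi)=A(A-\gamma e-q\Psi)-\gamma\big(He+qe(e-\Psi)\big).
\]
We claim that $He+qe(e-\Psi)\ge-2H^2$. Where $|\nabla h|\le L$ we have $\Psi\le e/\sqrt2$, so $qe(e-\Psi)\ge e^2/8$ and the claim follows by completing the square. Elsewhere $e\ge L^2/\sqrt2\ge2|A|$ if $\Lambda$ is large, so $e\le2|H|$ and the claim holds again. Thus
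\begin{equation}\label{Hbound}
\Big(\frac1n-2\gamma\Big)\int\rho^qH^2\le\int\rho^qA(A-\gamma e-q\Psi)+\int\rho^q\Ric_-|X|^2.
\end{equation}
Since $H=A-e$ and $0\le\gamma e+q\Psi\le e$, Young's inequality and \eqref{ricerror} give $\int e^2\lesssim m$. By \eqref{elementary},
\begin{equation}\label{saturated}
\int|X-\nabla h|^2\le\int\big(|\nabla h|^2-e\big)\lesssim\epsilon^{1/2}m.
\end{equation}

To bound the left side of \eqref{Hbound} from below, let $G(s)=s^{-q/2}(s^q-\beta^q)$. Expand $\int(\rho^{q/2}H+qbG(\rho))^2\ge0$ and use $\int(\rho^q-\beta^q)H=-q\int\rho^qe$. This yields
\begin{equation}\label{Hlower}
\int\rho^qH^2\ge q^2\Big(2b\int\rho^qe-b^2\int G(\rho)^2\Big).
\end{equation}

\emph{Step 3: return to $u$.} We have $v-\tau\Delta v=\tau\Div(\rho(X-\nabla h))$. By \eqref{saturated},
\[
\|v\|_2+\|\nabla v\|_2\lesssim\epsilon^{1/4}\sqrt m .
\]
Consequently
\[
\int|v||\nabla h|^2\lesssim\|v\|_2\|e\|_2+\int(|\nabla h|^2-e)\lesssim\epsilon^{1/4}m,\qquad\int\big||\nabla\rho|^2-|\nabla u|^2\big|\lesssim\epsilon^{1/4}m .
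\]
The functions $\rho^{q/2}A$, $\rho^{q-2}A$, $\rho^{q-2}$ and $G(\rho)$ differ by $\lesssim|v|$ from $u^{q/2-1}\Delta u$, $u^{q-3}\Delta u$, $u^{q-2}$ and $G(u)$, respectively. We may therefore replace $e$ and $2\Psi$ by $|\nabla\rho|^2/\rho^2$, using \eqref{saturated}, and then replace $\rho$ by $u$. Up to errors $\lesssim\epsilon^{1/4}m$, this turns
\[
2\int\rho^qA(A-\gamma e-q\Psi),\qquad\int\rho^qe,\qquad\int G(\rho)^2
\]
into $D_\gamma(u)$, $I_\gamma(u)$ and $\int G(u)^2\le N_\gamma(u)$. Now \eqref{ricerror}, \eqref{Hbound} and \eqref{Hlower} give \eqref{static} with an error $\lesssim\epsilon^{1/4}m$. This error is at most $\beta m$ for large $\Lambda$.
\end{proof}

\subsection{Bounded Solutions of the Heat Equation}

We use Lemma \ref{Bochner} twice. The case $\gamma=0$ gives the sharp constant. The case $\gamma>0$ prevents mass from escaping to regions of very low density.

\begin{lemma}\label{bounded}
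Let $0\le F\le1$ with $\int F\le m$ and $\K\le\beta^\Lambda m$. Put $u_t=\beta+\frac1\beta\int_0^\beta P_{t+r}F\,dr$. Then
\begin{align}
I(u_t)&\le\frac n{2t}\int F+C\beta m&&\text{for }\tfrac12\le t\le2,\label{sharp}\\
N_\gamma(u_2)&\le(2/\sigma)^{n\gamma}\big(N_\gamma(u_\sigma)+C\beta m/\sigma\big)&&\text{for }\beta\le\sigma\le2.\label{Renyi}
\end{align}
\end{lemma}

\begin{proof}
The function $u_t$ solves the heat equation and $\Delta u_t=(P_{t+\beta}F-P_tF)/\beta$. So it satisfies the hypotheses of Lemma \ref{Bochner} for every $t>0$. For $\beta^3\le t\le2$ take $b=n_\gamma/2t$. By \eqref{flow},
\[
\frac d{dt}\big(t^2I_\gamma(u_t)\big)\le\frac{n_\gamma}2N_\gamma(u_t)+4\beta m.
\]
At $t=\beta^3$ we have $t^2I_\gamma\le\beta^6\beta^{-4}m\le\beta m$. Since $N_\gamma(u_t)$ is nondecreasing, it follows that
\[
I_\gamma(u_t)\le\frac{n_\gamma}{2t}N_\gamma(u_t)+\frac{C\beta m}{t^2}.
\]
For $\gamma=0$ this is \eqref{sharp}. In general it gives $\frac d{dt}N_\gamma\le\frac{n\gamma}tN_\gamma+C\beta mt^{-2}$, which integrates to \eqref{Renyi}.
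\end{proof}

\subsection{Sparse Superpositions}

A single layer of a heat kernel may have too little mass for Lemma \ref{bounded} to be useful. We apply the lemma instead to a sparse random sum of layers, and read off information about the individual summands. From now on
\[
\gamma=\frac1{20n},\qquad\Lambda_1=4(4n+1)\Lambda,\qquad\chi_\delta(s)=(\sqrt s-\sqrt\delta)_+^2 .
\]
The function $\chi_\delta$ is convex and nondecreasing, with $\chi_\delta(s)\le s$ and $\chi_\delta''\le1/\delta$.

\begin{lemma}\label{sparse}
Let $0<\lambda\le\frac12$, $\delta=\lambda^{4n+1}$ and $\K\le\lambda^{\Lambda_1}m$. Let $(f_\xi)$ be a family of Lipschitz functions with values in $[0,1]$, indexed by a finite measure space with measure $\nu$. Suppose that
\[
\int f_\xi\,d\nu\le1\ \text{ on }M,\qquad\int|\{f_\xi>0\}|\,d\nu\le m,\qquad\int\|\nabla f_\xi\|_2^2\,d\nu\le\lambda^{-2}m.
\]
Then for $\frac12\le t_1\le t_2\le2$,
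\begin{align}
\int\!\!\int_M\big(f_\xi-\chi_\delta(P_2f_\xi)\big)\,d\nu&\le C\lambda^\gamma m,\label{noleak}\\
\int\!\!\int_{t_1}^{t_2}I\big(\chi_\delta(P_tf_\xi)\big)\,dt\,d\nu&\le\frac n2\log\frac{t_2}{t_1}\int\!\!\int_Mf_\xi\,d\nu+C\lambda m.\label{decoupled}
\end{align}
\end{lemma}

\begin{proof}
Let $\{\xi_i\}$ be a Poisson process of intensity $\delta^2\nu$. Put $f_i=f_{\xi_i}$, $S=\sum f_i$ and $F=\min(1,S)$. By \eqref{Poisson}, for every $t\ge0$,
\[
\EE\int_M\sum_{i<j}P_tf_i\,P_tf_j=\frac{\delta^4}2\int_M\Big(P_t\int f_\xi\,d\nu\Big)^2\le\delta^4m.
\]
Since $S-F\le\sum_{i<j}f_if_j$, we have $\EE\|S-F\|_1\le\delta^4m$. If $G\in C^{1,1}([0,\infty))$ and $G(0)=0$, then $|G(\sum a_i)-\sum G(a_i)|\le\|G''\|_\infty\sum_{i<j}a_ia_j$ for $a_i\ge0$. Hence, if also $|G'|,|G''|\le1/\delta$,
\begin{equation}\label{additive}
\Big|\EE\int_MG(P_tF)-\delta^2\int\!\!\int_MG(P_tf_\xi)\,d\nu\Big|\le2\delta^3m.
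\end{equation}
We apply Lemma \ref{bounded} to $F$ with $\beta=\delta^4$ and with $m'=m+\int F$ in place of $m$. Note that $\EE m'\le2m$.

To prove \eqref{noleak}, take $\sigma=\lambda^4$. For $r\le2\sigma$, conservation of mass and \eqref{spectral} give
\[
\int_{\{f_\xi=0\}}P_rf_\xi=\int_{\{f_\xi>0\}}(f_\xi-P_rf_\xi)\le\sqrt{2\sigma}\,|\{f_\xi>0\}|^{1/2}\|\nabla f_\xi\|_2 .
\]
The $\nu$-integral of the right side is at most $2\lambda m$. The function $s\mapsto(\beta+s)^q-\beta^q$ is increasing, subadditive and at most $\min(s^q,\beta^{-\gamma}s)$. Also $\beta^\gamma\ge\lambda$. Treating each summand separately on $\{f_i>0\}$ and on $\{f_i=0\}$, we find
\[
\EE N_\gamma(u_\sigma)\le\delta^2(m+2\beta^{-\gamma}\lambda m)\le3\delta^2m.
\]
As $\beta/\sigma\le\delta^2$, estimate \eqref{Renyi} yields $\EE N_\gamma(u_2)\le C\lambda^{-4n\gamma}\delta^2m$. The function $G(s)=s-\chi_\delta(s)$ is concave, and
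\[
G'(s)=\min(1,\sqrt{\delta/s})\le(2\delta)^\gamma(\beta+s)^{-\gamma}.
\]
So $\int G(P_2F)\le\int G(u_2-\beta)\le C\delta^\gamma N_\gamma(u_2)$. Since $\delta^\gamma\lambda^{-4n\gamma}=\lambda^\gamma$, inequality \eqref{additive} gives \eqref{noleak}.

To prove \eqref{decoupled}, let instead $G$ vanish on $[0,\delta]$ and satisfy $G''(s)=s^{-1}\one_{(\delta,1)}(s)$. Then $0\le G'\le\log(1/\delta)$, and
\[
-\frac d{dt}\int G(P_tf_\xi)=I\big(\chi_\delta(P_tf_\xi)\big),\qquad-\frac d{dt}\int G(u_t)\le I(u_t).
\]
For $t\ge\frac12$ we have $\|u_t-\beta-P_tF\|_2\le2\beta\sqrt{m'}$ by \eqref{spectral}. Both $G(u_t)$ and $G(P_tF)$ vanish outside a set of volume $3m'/\delta$, so their integrals differ by at most $C\delta^3\log(1/\delta)m'$. With \eqref{sharp} this gives
\[
\int G(P_{t_1}F)-\int G(P_{t_2}F)\le\frac n2\log\frac{t_2}{t_1}\int S+C\delta^3\log(1/\delta)m'.
\]
Take expectations, apply \eqref{additive}, and divide by $\delta^2$.
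\end{proof}

\subsection{Induction on Scales}

A \emph{minorant family at time $t$} is a family $(w^x)_{x\in M}$ of subsolutions on $[t,2t]$ with $w_s^x\le p_s(x,\cdot)$. Its \emph{defect} is
\begin{equation}\label{defect}
d(x)=\Big(1-\int w^x_{2t}\Big)+\Big(\int_t^{2t}I(w_s^x)\,ds-\frac n2\log2\Big)_+ .
\end{equation}

\begin{proposition}\label{Fisher}
There is $\alpha=\alpha(n)\in(0,\frac12]$ such that the following holds. Let $0\le\varphi\le1$, let $m>0$ satisfy $\int\varphi\le m$, and let $t>0$. Then there is a minorant family at time $t$ whose defect satisfies
\[
\int\varphi(x)\,d(x)\,dx\le Cm\Big(\frac{t\K}m\Big)^\alpha .
\]
\end{proposition}

\begin{proof}
Let $\eta(t)$ be the infimum of $\frac1m\int\varphi d$ over minorant families at time $t$. The zero family shows that $\eta\le1$. The heat kernel itself shows that $\eta(t)\to0$ as $t\to0$, by \eqref{short} and the identity $\frac d{ds}\int p_s\log p_s=-I(p_s)$.

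Put $\lambda=\lambda(t)=(t\K/m)^{1/\Lambda_1}$. We may assume $\lambda\le\frac1{n+2}$. It suffices to show that
\begin{equation}\label{recursion}
\eta(t)\le\eta(\lambda t)+C\lambda^\gamma .
\end{equation}
Indeed, $\lambda t\le t/4$, so iterating \eqref{recursion} gives $\eta(t)\le C\lambda(t)^\gamma$, which is the assertion with $\alpha=\gamma/\Lambda_1$.

Rescale the metric so that $t=1$, with $m$ scaling as a volume. Take a minorant family $w$ at time $\lambda$ with $\frac1m\int\varphi d\le\eta(\lambda)+\lambda\le2$. For some $s\in[\lambda,2\lambda]$,
\[
\int\varphi(x)I(w_s^x)\,dx\le(n+2)m/\lambda\le\lambda^{-2}m.
\]
Consider the functions $f_{x,\zeta}=\Ly_\zeta w_s^x$, with $0<\zeta\le2\sup p_s$ and $d\nu=\varphi(x)\,dx\,d\zeta$. By \eqref{layers} and $\int p_s(x,y)\,dx=1$, they satisfy the hypotheses of Lemma \ref{sparse} with $2m$ in place of $m$. Define
\[
\tilde w^x_r=\int_0^\infty\chi_\delta(P_{r-s}f_{x,\zeta})\,d\zeta,\qquad1\le r\le2.
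\]
This is a subsolution and $\tilde w_r^x\le P_{r-s}w_s^x\le p_r(x,\cdot)$. By \eqref{noleak} and monotonicity of mass,
\[
\int\varphi(x)\Big(1-\int\tilde w_2^x\Big)dx\le\big(\eta(\lambda)+C\lambda^\gamma\big)m.
\]
Next restrict $\nu$ to those $x$ for which the second term of the defect of $\tilde w^x$ is positive. The hypotheses of Lemma \ref{sparse} still hold. Apply \eqref{decoupled} with $t_1=1-s$ and $t_2=2-s$, and use the convexity and homogeneity of $I$. Since $\log(t_2/t_1)\le\log2+C\lambda$ and $\int w_s^x\le1$, the integral of that second term against $\varphi$ is at most $C\lambda m$. This proves \eqref{recursion}.
\end{proof}

\section{Lower Bounds for the Heat Kernel}\label{sec:lower}

In this section we show that most of the mass of the heat kernel lies where the kernel has at least its Euclidean order of magnitude.

\begin{thm}\label{HeatThm}
For every $\eta\in(0,1)$ there is $c=c(n,\eta)>0$ such that, for all $T>0$ and all $\phi\in W^{1,2}(M)$ with $0\le\phi\le1$,
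\[
\iint\phi(x)^2\min\big\{p_{2T}(x,y),\,cT^{-n/2}\big\}\,dy\,dx\le\eta\,\En_T(\phi)+c^{-1}T\K .
\]
\end{thm}

Fix $T$, $\phi$ and a number $m\ge\En_T(\phi)+T\K$. For a function $f$ on $M$ write $\langle f\rangle=\frac1m\int\phi^2f$. Put $t_j=2^{-j}T$ and
\[
\Theta_j^x(z)=\int\big(p_{t_j}(x,y)-e^z\big)_+dy,\qquad\text{so that}\qquad1-\Theta^x_j(z)=\int\min\{p_{t_j}(x,y),e^z\}\,dy .
\]
As a function of $z$, $\Theta_j^x$ decreases continuously from $1$ to $0$, strictly while it is positive. By Jensen's inequality it is nondecreasing in $j$. Let $d_j$ be the defect of the family at time $t_j$ given by Proposition \ref{Fisher} with $\varphi=\phi^2$. Then
\begin{equation}\label{dj}
\langle d_j\rangle\le C2^{-\alpha j}(T\K/m)^\alpha\le C2^{-\alpha j}.
\end{equation}

\subsection{Two Estimates on the Distribution of Values}

The first estimate says that on average the logarithm of the kernel decreases no faster than in $\R^n$.

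\begin{lemma}\label{drop}
For every $x$, every $j\ge0$ and every interval $Z\subset\R$ of finite length $\ell\ge1$,
\[
\int_Z(\Theta_j^x-\Theta_{j-1}^x)\,dz\le\frac n2\log2+\ell\,d_j(x).
\]
\end{lemma}

\begin{proof}
Let $G(s)=\int_Z(s-e^z)_+dz$, so that $0\le G'\le\ell$ and $0\le G''(s)\le1/s$. Write $t=t_j$, $w=w^x$ and $p_s=p_s(x,\cdot)$. Testing $\partial_sw\le\Delta w$ with $\ell-G'(w)$ gives
\[
\int G(w_t)-\int G(w_{2t})\le\int_t^{2t}I(w_s)\,ds+\ell\int(w_t-w_{2t}).
\]
Moreover $\int G(p_t)\le\int G(w_t)+\ell(1-\int w_t)$ and $G(w_{2t})\le G(p_{2t})$. Adding these inequalities proves the lemma.
\end{proof}

An average alone would allow a small part of the mass to stay at a very high level while the rest falls quickly. The second estimate rules this out by using the symmetry of the kernel.

\begin{lemma}\label{twopoint}
For $j\ge1$ there is a function $R_j\ge0$ with $\langle R_j\rangle\le C2^{-\alpha j}$ such that, for all $x$ and $z$,
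\[
\Theta_j^x(z+j)\big(1-\Theta^x_{2j}(z)\big)\le e^{-j}+R_j(x).
\]
\end{lemma}

\begin{proof}
Let $s=t_{2j}$ and let $w$ be the family at time $t_{j+1}$. Choose $t\in[t_{j+1},t_j]$ with $\int\phi(y)^2I(w_t^y)\,dy\le Cm/t_j$. Define
\[
R_j(x)=\iint p_s(x,x')\big(p_t(x,y)-p_t(x',y)\big)_+\,dx'\,dy.
\]
The set $S=\{p_t(x,\cdot)>e^{z+j}\}$ has volume at most $e^{-z-j}$. Since $t\le t_j$, for every $x'$ we have
\[
\Theta_j^x(z+j)\le\int_Sp_t(x,y)\,dy\le\int_Sp_t(x',y)\,dy+\int\big(p_t(x,y)-p_t(x',y)\big)_+dy.
\]
Integrate in $x'$ against $\min\{p_s(x,x'),e^z\}$. The first term on the right contributes at most $e^z|S|\le e^{-j}$, and the second at most $R_j(x)$.

It remains to bound $\int\phi(x)^2R_j(x)\,dx$. By \eqref{Hellinger}, replacing the weight $\phi(x)^2$ by $\phi(y)^2$ costs at most
\[
\iint p_t(x,y)|\phi(x)^2-\phi(y)^2|\le C\sqrt{t/T}\,m\le C2^{-j/2}m .
\]
By symmetry $w_t^y\le p_t(\cdot,y)$, and therefore
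\[
\big(p_t(x,y)-p_t(x',y)\big)_+\le\big(p_t(y,x)-w_t^y(x)\big)+|w_t^y(x)-w_t^y(x')|.
\]
By \eqref{Hellinger}, the integral of the right side against $p_s(x,x')\,dx\,dx'$ is at most $d_{j+1}(y)+(2sI(w_t^y))^{1/2}$. Integrating against $\phi(y)^2dy$ gives at most $C(2^{-\alpha j}+2^{-j/2})m$.
\end{proof}

\subsection{Summation over Scales}

\begin{proof}[Proof of Theorem \ref{HeatThm}]
Put $a=\alpha/2$ and let $j_0$ be a large integer. Call $x$ \emph{good} if $d_j(x)\le2^{-aj}$ and $R_j(x)\le2^{-aj}$ for all $j\ge j_0$. By Markov's inequality, the set $B$ of the remaining points satisfies $\langle\one_B\rangle\le C2^{-aj_0}$. Fix a good point $x$ and drop it from the notation. For $j\ge j_0$ and all $z$,
\begin{equation}\label{S}
\Theta_j(z+j)\big(1-\Theta_{2j}(z)\big)\le2\cdot2^{-aj}.
\end{equation}
Define $z_j$ by $\Theta_j(z_j)=\frac12$. This is a nondecreasing sequence.

\emph{Step 1: $z_{2j}-z_j\le11nj$ for $j\ge j_0$.} Suppose not, and let $Z=[z_j,z_j+11nj]$. On $Z$ we have $\Theta_j\le\frac12\le\Theta_{2j}$. For large $j_0$, \eqref{S} shows that for each $z$ either $\Theta_j(z+j)\le\frac14$ or $\Theta_{2j}(z)\ge\frac34$. So whenever $z$ and $z+j$ both lie in $Z$, the function $\Theta_{2j}-\Theta_j$ is at least $\frac14$ at one of them. With Lemma \ref{drop} we get
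\[
\frac{10nj}8\le\int_Z(\Theta_{2j}-\Theta_j)\le\frac{nj}2+11nj\sum_{i>j_0}2^{-ai}.
\]
This is false for large $j_0$.

\emph{Step 2: concentration near $z_j$.} Let $j\ge2j_0$ and $i=\lfloor j/2\rfloor$. From \eqref{S},
\[
\Theta_j(z_{2j}+j)\le4\cdot2^{-aj},\qquad1-\Theta_j(z_i-i)\le1-\Theta_{2i}(z_i-i)\le4\cdot2^{-ai}.
\]
By Step 1, $z_{2j}\le z_j+11nj$ and $z_j\le z_{4i}\le z_i+33ni$. Hence
\begin{equation}\label{conc}
\Theta_j(z_j+20nj)+\big(1-\Theta_j(z_j-20nj)\big)\le C2^{-aj/2}.
\end{equation}

\emph{Step 3: the position of $z_j$.} For an interval $Z=[z^-,z^+]$ put $\mu_j(Z)=z^-+\int_Z\Theta_j$. Let $Z_j=[z_j-40nj,z_j+40nj]$. The derivatives of $\mu_j(Z)$ in $z^-$ and $z^+$ are $1-\Theta_j(z^-)$ and $\Theta_j(z^+)$. Since $0\le z_{j+1}-z_j\le11nj$, estimate \eqref{conc} gives
\[
|\mu_j(Z_j)-\mu_j(Z_{j+1})|\le Cj2^{-aj/2}.
\]
Combining this with Lemma \ref{drop} on $Z_{j+1}$, we obtain for $j\ge2j_0$
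\begin{equation}\label{monotone}
\mu_j(Z_j)+\frac n2\log t_j\ge\mu_{j+1}(Z_{j+1})+\frac n2\log t_{j+1}-Cj2^{-aj/2}.
\end{equation}

We now let $j\to\infty$. Let $y$ have density $p_{t_j}(x,\cdot)$ and let $U$ be independent and uniform on $(0,1)$. The random variable $Y_j=\log(Up_{t_j}(x,y))$ has tail function $\Theta_j$ and median $z_j$, and $\mu_j(Z)$ is the mean of its nearest point projection to $Z$. By \eqref{short},
\[
\EE Y_j=-\frac n2\log(4\pi et_j)-1+o(1),\qquad\sup Y_j\le\EE Y_j+O(1).
\]
Markov's inequality then gives $\sup Y_j\le z_j+O(1)$. So for large $j$ the variable $Y_j$ never exceeds the right endpoint of $Z_j$, and $\mu_j(Z_j)\ge\EE Y_j$. Summing \eqref{monotone} shows that $\mu_j(Z_j)\ge-\frac n2\log t_j-C$ for all $j\ge2j_0$, with $C$ depending only on $n$.

Put $j_1=2j_0$. Since $z_{j_1}\ge\mu_{j_1}(Z_{j_1})-40nj_1$, estimate \eqref{conc} gives $1-\Theta^x_{j_1}(z_*)\le C2^{-aj_0}$ for every good $x$, where $z_*=-\frac n2\log T-Cj_0$. Therefore
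\[
\langle1-\Theta_{j_1}(z_*)\rangle\le C2^{-aj_0}.
\]

\emph{Step 4: from time $t_{j_1}$ to time $2T=t_{-1}$.} Apply Lemma \ref{drop} on $Z=[z_*-\ell,z_*]$ for $j=0,\dots,j_1$, and divide by $\ell$. By monotonicity in $z$ and \eqref{dj},
\[
\langle1-\Theta_{-1}(z_*-\ell)\rangle\le C2^{-aj_0}+\frac{n(j_1+1)}{\ell}+C(T\K/m)^\alpha .
\]
Choose $j_0$ and then $\ell$ so that the first two terms are at most $\eta/3$ each. Finally take $m=\En_T(\phi)+T\K/c$, with $c\le1$ so small that $Cc^\alpha\le\eta/3$ and $cT^{-n/2}\le e^{z_*-\ell}$. The integral in the theorem is then at most $\eta m$.
\end{proof}

\section{Coverings and Sweepouts}\label{sec:sweep}

In this section we prove Theorems \ref{CoverThm} and \ref{MainThm}. It is important that the exceptional set $J$ does not depend on the set being covered. This is why the curvature term in \eqref{main} does not grow with $k$.

\subsection{The Exceptional Set}

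Given $t,\eta,c>0$, put $\zeta_0=ct^{-n/2}$ and
\[
\bar p_s=\frac1{\eta^2t}\int_s^{s+\eta^2t}p_r\,dr,\qquad\chi(W)=\int_{\zeta_0}^\infty\Ly_\zeta W\,d\zeta=\frac{(W-\zeta_0/2)_+^2}{W}.
\]
The function $\chi$ is convex, nondecreasing and $1$-Lipschitz, and $0\le W-\chi(W)\le\min(W,\zeta_0)$.

\begin{lemma}\label{blobs}
For each $\theta\in(0,1)$ there are $\eta\in(0,\frac12]$, $c>0$ and $\Gamma\ge1$, depending only on $n$ and $\theta$, with the following property. For every $t>0$ there are a set $J_0$ with $|J_0|\le\Gamma t\K$ and a family $(W^x)_{x\in M}$ of subsolutions on $[t,\frac32t]$ such that $W_s^x\le\bar p_s(x,\cdot)$, $tI(W_s^x)\le\Gamma$, and the function $b(x)=1-\int\chi(W^x_{3t/2})$ satisfies
\begin{equation}\label{formbound}
\int_Eb\le\theta\Cp_t(E)\qquad\text{for all }E\subset M\setminus J_0 .
\end{equation}
\end{lemma}

\begin{proof}
Let $\eta$ be small and let $c$ be given by Theorem \ref{HeatThm}. Call a subsolution $W$ on $[t,\frac32t]$ a \emph{candidate} at $x$ if $W_s\le\bar p_s(x,\cdot)$ and $tI(W_s)\le n/\eta^2$ for all $s$. Let $b_*(x)$ be the infimum of $1-\int\chi(W_{3t/2})$ over the candidates at $x$. The kernel $\bar p$ is positive and continuous. So if $W$ is a candidate at $x$, then $(1-\eta)W$ is a candidate at all points within a fixed distance of $x$. Using a fine finite partition of $M$, we can thus choose a family of candidates $W^x$ with $b\le b_*+3\eta$.

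Let $E\subset M$, and let $\phi\in W^{1,2}(M)$ satisfy $0\le\phi\le1$ and $\phi=1$ on $E$. Apply Proposition \ref{Fisher} with $\varphi=\phi^2$ and $m=\En_t(\phi)+\eta^{-1/\alpha}t\K$. It gives a minorant family $w$ at time $t$ with $\int\phi^2d\le C\eta m$. We claim that
\begin{equation}\label{bstar}
b_*(x)\le3d(x)+C\eta+\int\min\{p_{2t}(x,y),\zeta_0\}\,dy.
\end{equation}
We may assume $d(x)\le1$, so that $\int_t^{2t}I(w_s^x)\,ds\le n$. Then the average $W_s$ of $w^x_r$ over $r\in[s,s+\eta^2t]$ is a candidate at $x$. Hence
\[
b_*(x)\le d(x)+\int\min\{\bar p_{3t/2}(x,y),\zeta_0\}\,dy.
\]
Choose $s\in[\frac32t,2t]$ with $I(w_s^x)\le2n/t$. By \eqref{Hellinger}, $\|\bar p_s(x,\cdot)-p_s(x,\cdot)\|_1\le2d(x)+C\eta$. Jensen's inequality, applied from $\bar p_{3t/2}$ to $\bar p_s$ and from $p_s$ to $p_{2t}$, now gives \eqref{bstar}.

Integrate \eqref{bstar} against $\phi^2$, use Theorem \ref{HeatThm}, and take the infimum over $\phi$. If $\eta$ is small in terms of $n$ and $\theta$, we get
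\begin{equation}\label{inhom}
\int_Eb\le\frac\theta2\Cp_t(E)+C(n,\theta)\,t\K\qquad\text{for all }E\subset M.
\end{equation}
Take a maximal disjoint collection of sets $E$ with $\int_Eb>\theta\Cp_t(E)$. These sets have positive volume, so the collection is countable. Let $J_0$ be its union. Then \eqref{formbound} holds by maximality. If $E$ is a finite union of members of the collection, subadditivity gives $\theta\Cp_t(E)\le\int_Eb$. So \eqref{inhom} yields $|E|\le\Cp_t(E)\le2\theta^{-1}C(n,\theta)t\K$, and the same bound holds for $|J_0|$.
\end{proof}

\subsection{Covering by Sets of Small Capacity}

\begin{proof}[Proof of Theorem \ref{CoverThm}]
We use the objects of Lemma \ref{blobs}. Let $\bar P_s$ be the operator with kernel $\bar p_s$, and let $\Pi$ be its average over $s\in[t,\frac32t]$. Thus $\Pi$ is an average of operators $P_r$ with $t\le r\le2t$. Put
\[
J=\{\Pi\one_{J_0}\ge\tfrac14\}.
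\]
By \eqref{spectral}, $\Cp_t(J)\le16\,\En_t(\Pi\one_{J_0})\le32\Gamma t\K$.

Let $E$ have positive volume. Choose $\phi$ with $0\le\phi\le1$, $\phi=1$ on $E$ and $m:=\En_{t/\theta}(\phi)\le2\Cp_{t/\theta}(E)$. The set $\Omega=\{\phi>\frac14\}\setminus J_0$ satisfies $|\Omega|\le\Cp_t(\Omega)\le16m$. Consider the family
\[
f_{x,s,\zeta}=\Ly_\zeta W_s^x,\qquad x\in\Omega,\quad t\le s\le\tfrac32t,\quad\zeta_0\le\zeta\le2\sup p_t,\qquad d\nu=\frac2t\,dx\,ds\,d\zeta .
\]
Put $\bar w=\int f\,d\nu$ and $\mathcal I=\int|\nabla f|^2d\nu$. By \eqref{layers}, $\nu\{f(y)>0\}\le2$ for each $y$. With the Cauchy--Schwarz inequality and \eqref{layers} again, we get
\begin{equation}\label{moments}
\int\bar w\le16m,\qquad t\int\mathcal I\le16\Gamma m,\qquad|\nabla\bar w|^2\le\Big(\int|\nabla f|\,d\nu\Big)^2\le2\mathcal I .
\end{equation}

\emph{Step 1: the set where $\bar w$ is small.} The function
\[
\psi_s=\bar P_s\one_\Omega-\int_\Omega\chi(W_s^x)\,dx
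\]
takes values in $[0,1]$ and satisfies $\partial_s\psi_s\ge\Delta\psi_s$. Its mass is nondecreasing and ends at $\int_\Omega b\le16\theta m$. Testing with $1-\psi_s$ gives $\int_t^{3t/2}\|\nabla\psi_s\|_2^2\,ds\le\int_\Omega b$. So the time average $\psi=\Pi\one_\Omega-\bar w$ has $\En_t(\psi)\le48\theta m$. The spectral theorem also gives $\En_t(\phi-\Pi\phi)\le3t\|\nabla\phi\|_2^2\le3\theta m$. Hence
\[
\phi_1=4\big(|\phi-\Pi\phi|+\psi\big)\qquad\text{satisfies}\qquad\En_t(\phi_1)\le2000\,\theta m.
\]
Since $\one_\Omega\ge\phi-\frac14-\one_{J_0}$, on $E\setminus J$ we have
\[
\bar w\ge\Pi\phi-\tfrac12-\psi\ge\tfrac12-\tfrac14\phi_1 .
\]
So at almost every point of $E\setminus J$, either $\phi_1\ge1$ or $\bar w\ge\frac14$.

\emph{Step 2: a random covering.} Let $f_1,\dots,f_N$ be the functions selected by a Poisson process of intensity $B\nu$, where $B\ge1$. Put
\[
E_i=\{f_i>0\},\qquad\phi_2=\min\{1,(8\bar w-1)_+\}\prod_i(1-f_i).
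\]
By \eqref{Poisson} and \eqref{moments},
\[
\EE\prod_i(1-f_i)^2\le e^{-B\bar w},\qquad\EE\Big|\nabla\prod_i(1-f_i)\Big|^2\le(B+2B^2)\,\mathcal I\,e^{-B\bar w}.
\]
The function $\phi_2$ vanishes where $\bar w\le\frac18$. So \eqref{moments} gives $\EE\,\En_t(\phi_2)\le C\Gamma B^2e^{-B/8}m$. Fix $B=B(n,\theta)$ so that this is at most $\theta m$.

If $f_i=\Ly_\zeta W$, then $2\Ly_{\zeta/2}W\ge1$ on $E_i$. This function is supported in $\{W\ge\zeta/4\}$, and $|\nabla\Ly_{\zeta/2}W|^2\le4\zeta^{-1}|\nabla W|^2/W$. Therefore
\[
\Cp_t(E_i)\le\En_t(2\Ly_{\zeta/2}W)\le\frac{16(1+\Gamma)}\zeta\le\frac{32\Gamma}c\,t^{n/2}.
\]
By \eqref{layers}, $\int_0^\infty\En_t(2\Ly_{\zeta/2}W)\,d\zeta\le C\Gamma$, and so $\EE\sum_i\Cp_t(E_i)\le CB\Gamma m$.

By Markov's inequality, some realization has $\En_t(\phi_2)\le3\theta m$ and $\sum_i\Cp_t(E_i)\le3CB\Gamma m$. Let $E_0=E\setminus(J\cup E_1\cup\dots\cup E_N)$. On $E_0$ all $f_i$ vanish, so $\phi_1+\phi_2\ge1$ there by Step 1. Thus $\Cp_t(E_0)\le2\En_t(\phi_1)+2\En_t(\phi_2)$, and \eqref{cover} holds with $C_0=10^4$.
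\end{proof}

\subsection{Proof of the Main Result}

Call a set $E$ \emph{$t$-regular} if $\Per(E)\le3\Cp_t(E)/\sqrt t$.

\begin{lemma}\label{regular}
Every set $E$ is contained in a $t$-regular set of capacity at most $8\Cp_t(E)$.
\end{lemma}

\begin{proof}
We may assume $|E|>0$. Choose $\phi$ with $0\le\phi\le1$, $\phi=1$ on $E$ and $\En_t(\phi)\le2\Cp_t(E)$. Since $\int|\nabla\phi^2|\le\En_t(\phi)/\sqrt t$, the coarea formula gives $s\in(\frac14,1)$ with $\Per\{\phi^2>s\}\le3\Cp_t(E)/\sqrt t$. This set contains $E$, and its capacity is at most $\En_t(2\phi)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{MainThm}]
Fix $\theta$ by $8C_0\sqrt\theta=\frac12$. Let $r>0$ and $r_j=\theta^{j/2}r$, and put $c_j(E)=\Cp_{r_j^2}(E)/r_j$.

\emph{Step 1: a hierarchy of coverings.} We define finite collections $\mathcal F_j$ of labelled sets, starting from $\mathcal F_0=\{M\}$. Apply Theorem \ref{CoverThm} with $t=r_j^2$ to each $E\in\mathcal F_{j-1}$, and enlarge the resulting sets by Lemma \ref{regular}. This covers $E$ by an ordered list $J_j,E_0,\dots,E_N$ of $r_j^2$-regular sets, which we call its children. The set $J_j$ is the same for all $E$, and
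\begin{equation}\label{children}
c_j(J_j)\le Cr_j\K,\quad c_j(E_0)\le\tfrac12c_{j-1}(E),\quad\max_{i\ge1}c_j(E_i)\le Cr_j^{n-1},\quad\sum_{i\ge0}c_j(E_i)\le Cc_{j-1}(E).
\end{equation}
Let $\mathcal F_j$ consist of all these children, with $J_j$ listed once. A \emph{path} is a sequence that starts at $M$ and in which each set is a child of the previous one.

Consider any $k$ infinite paths, and let $s_j$ be the sum of $c_j$ over the distinct members of $\mathcal F_j$ that they visit. Then $s_0=V/r$, and by \eqref{children}
\[
s_j\le\tfrac12s_{j-1}+C\big(kr_j^{n-1}+r_j\K\big).
\]
So $s_j\le\bar s_j$, where $\bar s_j$ solves this recursion with equality. By regularity and \eqref{children}, the distinct children of the visited members of $\mathcal F_{j-1}$ have total perimeter at most $\pi_j=C(\bar s_{j-1}+r_j\K)$. The numbers $\pi_j$ do not depend on the paths, and
\begin{equation}\label{total}
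\sum_{j\ge1}\pi_j\le C\Big(\frac Vr+kr^{n-1}+r\K\Big).
\end{equation}

\emph{Step 2: a function on $M$.} Almost every point determines an infinite path, by passing at each step to the first child that contains it. The points whose paths have a given initial segment of length $j$ form a \emph{cell} of level $j$. Such a cell lies in a member of $\mathcal F_j$, so its volume is at most $r_j\bar s_j$, which tends to zero. Order the cells of each level lexicographically. Assign to them consecutive closed subintervals of $[0,V]$ whose lengths are their volumes. The intervals of the cells containing a point $x$ are nested, and we let $u(x)$ be their common point. Then $u$ pushes the volume forward to Lebesgue measure on $[0,V]$.

Given $\sigma\in[0,V]$, choose an infinite path whose intervals all contain $\sigma$. Let $A_j(\sigma)$ be the union of the cells of level $j$ that precede the cell of this path. Then $A_j(\sigma)\to\{u<\sigma\}$ in measure. Moreover, $A_j(\sigma)$ belongs to the Boolean algebra generated by the children of the sets of levels $0,\dots,j-1$ on the path.

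\emph{Step 3: the sweepout.} We use the polynomial construction of Gromov and Guth \cite{Gr,Gu2}. For a nonzero real polynomial $Q$ of degree at most $k$, let $A_Q=\{Q(u)<0\}$. This set is a Boolean combination of at most $k$ sets $\{u<\sigma\}$. Apply \eqref{Boolean} to the same combination of the sets $A_j(\sigma)$, and let $j\to\infty$. By Step 1 and the lower semicontinuity of perimeter, for every open set $U$ and every $i\ge0$,
\begin{equation}\label{local}
\Per(A_Q;U)\le\sum_{1\le j\le i}\ \sum_{E\in\mathcal F_j}\Per(E;U)+\sum_{j>i}\pi_j .
\end{equation}
The level sets of $u$ are null. So $A_Q$ depends continuously on $Q$ in measure, and $A_{-Q}$ is the complement of $A_Q$. Hence $[Q]\mapsto\partial A_Q$ is a continuous map on $\mathbb{RP}^k$ which pulls $\bar\lambda$ back to the generator of $H^1(\mathbb{RP}^k;\mathbb Z_2)$. It is therefore a $k$-sweepout.

This sweepout has no concentration of mass. Indeed, the last sum in \eqref{local} is small for large $i$, and for fixed $i$ the double sum is a finite measure without atoms. Taking $i=0$ and using \eqref{total}, we obtain
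\[
\omega_k(M)\le C\Big(\frac Vr+kr^{n-1}+r\K\Big).
\]
Choose $r=\min\{(V/k)^{1/n},(V/\K)^{1/2}\}$, and let $\K$ decrease to $\int_M\Ric_-$.
\end{proof}

\subsection{Optimality}\label{sec:examples}

The first term in \eqref{main} has the correct order by the Weyl law \cite{LMN}. For the second, let $\Sigma$ be a closed surface of genus two. Its fundamental group maps onto a free group of rank two, so $\Sigma$ has covers $\Sigma_d$, of degrees $d\to\infty$, whose coset graphs are expanders. Let $Y$ be a closed connected $(n-2)$-manifold and fix a metric on $\Sigma\times Y$. The covers $M_d=\Sigma_d\times Y$ then have Cheeger constants bounded away from zero \cite{Bro}. Every $1$-sweepout contains a cycle that bisects the volume. So there is $c>0$ with
\begin{equation}\label{expander}
\omega_1(M_d)\ge c\,|M_d|\qquad\text{for all }d .
\end{equation}
Since $\int_{M_d}\Ric_-$ is proportional to $|M_d|$, the second term in \eqref{main} also has the correct order.

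If $n\ge4$ and $Y$ is a sufficiently small round sphere, the product metrics on $M_d$ have positive scalar curvature. By \eqref{expander}, one cannot replace $\Ric_-$ in \eqref{main} by the negative part of the scalar curvature.

Finally, let $0<p<1$ and let $Y$ be a flat torus. Give $\Sigma$ a flat metric with two cone points of angle $4\pi$. Replace the balls of radius $\varrho$ about them by rescaled copies of a fixed smooth cap. The resulting metrics are uniformly bi-Lipschitz equivalent, so \eqref{expander} holds with $c$ independent of $\varrho$. On the other hand,
\[
\frac1{|M_d|}\int_{M_d}\Ric_-^p=O(\varrho^{2-2p}).
\]
Letting $\varrho\to0$ and $d\to\infty$ shows that the answer to Question \ref{Question} is negative for $p<1$.

\end{document}
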